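\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\newtheorem{problem}{Problem}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1. }\em}{\smallskip}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\med}{med}

\title{Subpolynomial Lipschitz Testing on Every Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Lipschitz testing} problem of Jha and Raskhodnikova [FOCS'11], we know a metric on $n$ points and may query a real-valued function on them. The goal is to tell Lipschitz functions from those that must be changed on $\eps n$ points to become Lipschitz. Logarithmically many queries suffice on grids. For arbitrary metrics, the best known bound has been $O(\sqrt{n/\eps})$.

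We give an adaptive tester with one-sided error that makes $n^{O(1/\log\log n)}$ queries, for every metric and every fixed $\eps$. The bound does not depend on the aspect ratio of the metric, or on the range or precision of the function. It holds for every property that is closed under pointwise medians. This includes the real or integer solutions of any linear system with two variables per inequality, and all sublattices of $\R^n$. The main new step shows that a few sampled values, carried along short walks of constraints, cut the real line at every point into few intervals that are fine enough to locate a violation.

We also observe that non-adaptive Lipschitz testers need $n^{1/2-o(1)}$ queries on some metrics. So the worst-case query exponent is $1/2$ without adaptivity and $0$ with it.
\end{abstract}

\section{Introduction}

A function $f:V\to\R$ on a metric space $(V,d)$ is \emph{Lipschitz} if $|f(u)-f(v)|\le d(u,v)$ for all $u,v\in V$. It is \emph{$\eps$-far} from a property if it differs from every function with that property on at least $\eps|V|$ points. This paper is about the following task.

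\begin{problem}[Lipschitz Testing]
A metric space $(V,d)$ with $n\geq 2$ points and a number $0<\eps\le 1/2$ are known. Given query access to $f:V\to\R$, accept if $f$ is Lipschitz and reject if $f$ is $\eps$-far from Lipschitz, in each case with probability at least $2/3$.
\end{problem}

As usual in this setting, only queries are counted. A tester has \emph{one-sided error} if it never rejects a function with the property, and is \emph{non-adaptive} if it chooses all its queries in advance.

Jha and Raskhodnikova~\cite{JR13} introduced the problem, with applications to data privacy. It is well understood on the grid $[k]^D$, where Chakrabarty and Seshadhri~\cite{CS13} gave a tester with $O(\eps^{-1}D\log k)$ queries, and Chakrabarty \emph{et al.}~\cite{CDJS15} proved a matching lower bound for constant $\eps$. These testers rely on the product structure of the grid. For an arbitrary metric, the best bound we are aware of comes from the birthday argument that Fischer \emph{et al.}~\cite{FLN02} gave for monotonicity on posets. A far function has $\Omega(\eps n)$ disjoint violated pairs, so $O(\sqrt{n/\eps})$ random points are likely to contain one of them. Yoshida~\cite{Yos26} recently showed that this argument is essentially optimal for \emph{non-adaptive} testing of real-valued monotonicity. The power of adaptive testers has remained open.

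\begin{question}\label{q:main}
For fixed $\eps$, does Lipschitz testing on a worst-case metric require $n^{\Omega(1)}$ queries?
\end{question}

\subsection{Our Results}

\paragraph{A tester for every metric.} The answer to Question~\ref{q:main} is no. Our bounds have the form
\[
q(n,\eps)=n^{O(1/\log(2+r))},\qquad\text{where } r=\frac{\log n}{\log(1/\eps)}
\]
and the hidden constant is absolute. This is $n^{O(1/\log\log n)}$ for fixed $\eps$, and it is $n^{o(1)}$ whenever $\eps=n^{-o(1)}$.

\begin{theorem}\label{thm:lip}
On every $n$-point metric space, the Lipschitz property of real-valued functions has a one-sided tester with $q(n,\eps)$ queries.
\end{theorem}

The function may take arbitrary real values, and the distances may span any number of scales. Range restrictions matter elsewhere in this area: the lookup complexity of the local Lipschitz filters of Lange \emph{et al.}~\cite{LLRV23}, for instance, grows with the size of the range. We note that Theorem~\ref{thm:lip} is a bound on queries only. The tester comes from a minimax argument, and we make no claim about its running time.

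\paragraph{Two variables per constraint.} Call a nonempty set $\cP\subseteq\R^V$ \emph{median-closed} if the pointwise median of any three members of $\cP$ is again a member. This is the only fact about Lipschitz functions that we use.

\begin{theorem}\label{thm:median}
Every median-closed property $\cP\subseteq\R^V$ with $|V|=n$ has a one-sided tester with $q(n,\eps)$ queries.
\end{theorem}

\begin{corollary}\label{cor:tvpi}
Fix a feasible system of linear inequalities in $n$ variables, with at most two variables per inequality, where each variable ranges over a prescribed subset of $\R$. Being a solution of the system can be tested with $q(n,\eps)$ queries.
\end{corollary}

Corollary~\ref{cor:tvpi} covers feasible potentials of a weighted digraph and integer programs with two variables per inequality. Monotonicity on a poset and the satisfying assignments of a 2-CNF are also special cases. Two variables cannot be replaced by three, since some 3-CNF formulas need $\Omega(n)$ queries~\cite{BHR05}.

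Testing assignments to a known constraint system was studied by Bhattacharyya and Yoshida~\cite{BY13} and by Chen, Valeriote and Yoshida~\cite{CVY16}. Their results concern fixed finite domains, and for general majority-closed constraints their bounds are polynomial in $n$. Median-closed constraints over infinite domains were studied by Bodirsky and Mamino~\cite{BM18}, who considered the feasibility problem. Section~\ref{sec:apps} has further consequences of Theorem~\ref{thm:median}, for lattices, stable matchings and vector-valued maps.

\paragraph{Adaptivity is needed.} A short reduction transfers the lower bound of~\cite{Yos26} to the Lipschitz property.

\begin{theorem}\label{thm:nonadaptive}
Fix $\delta>0$ and $0<\eps\le1/8$. For infinitely many $n$ there is an $n$-point metric on which every non-adaptive Lipschitz tester makes $\Omega(n^{1/2-\delta})$ queries, even with two-sided error.
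\end{theorem}

\subsection{Intuition}

Think of the constraints as edges of a graph. A far function $f$ violates a large matching $M_f$, but these edges may be a tiny fraction of all edges. By the minimax principle we may assume that $f$ comes from a known distribution. We query random points until further samples would reveal little about a random edge of $M_f$. Then we weight each edge by its conditional probability of lying in $M_f$, and look at short random walks in the weighted graph.

\begin{enumerate}
\item Suppose some walk stays concentrated. Then a small set of vertices spans a lot of weight, so it often contains many edges of $M_f$. We recurse on that set. The density of the matching deteriorates, but slowly enough to allow $\Omega(\log\log n)$ levels.

\item Suppose all walks spread out. We claim that a random weighted edge is violated with good probability. If $f$ had a small range, this would follow from the fact that a few samples make the values at the two ends of a typical edge nearly independent. An edge that is a real candidate for $M_f$ is violated when its first end is fairly high and its second is fairly low, and by independence these two events often happen together.

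\item For real values that argument fails, because the number of samples needed for independence grows with the entropy of a value. Nor can we round to a fixed grid. The two ends of an edge may move together, with a slack far smaller than the uncertainty in either value, and the relevant scale differs from edge to edge. We let the samples define the rounding instead. Each sampled value is carried along all short walks, as if every constraint on the walk were tight. This leaves each vertex with a set of thresholds, and its position among them has polylogarithmic entropy. We show that almost every satisfied edge has a threshold inside its slack, so the rounding loses almost nothing. The reason is that among three independent walks from a vertex, the value carried by the first is the median with probability $1/3$, and it must then be crossed somewhere along the other two.
\end{enumerate}

The first case adapts an argument of Arora, Barak and Steurer~\cite{ABS15}. The second uses conditioning to reduce correlations, due to Montanari~\cite{Mon08} and Raghavendra and Tan~\cite{RT12}, and the passage from global to local correlation of Barak, Raghavendra and Steurer~\cite{BRS11}. A related split between dense pieces and estimation from samples appears in the quantum graph collision algorithm of Cornelissen \emph{et al.}~\cite{CGK26}. In the third case we count progress as Larsen and Williams~\cite{LW17} do, by the pairs that no certificate has covered yet. The construction of the thresholds is, to our knowledge, new.

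\section{Testing Median-Closed Properties}

This section proves the general result.

\begin{reminder}{Theorem~\ref{thm:median}}
Every median-closed property $\cP\subseteq\R^V$ with $|V|=n$ has a one-sided tester with $q(n,\eps)$ queries.
\end{reminder}

We first reduce testing to a search problem. A \emph{monotone system} is a simple bipartite graph $G=(L\cup R,E)$ on $N$ vertices, together with a forbidden set $F_e\subseteq\R^2$ for each edge $e=(u,v)\in L\times R$. We require that $F_e$ is closed under increasing the first coordinate and decreasing the second. A function $f:L\cup R\to\R$ \emph{violates} $e$ if $(f(u),f(v))\in F_e$, and otherwise \emph{satisfies} it. Call $f$ \emph{$\eps$-bad} if it violates a matching with at least $\eps N$ edges. A search \emph{succeeds} if it queries both ends of a violated edge.

\begin{theorem}\label{thm:search}
Consider a monotone system on $N$ vertices. Let $0<\eps\le1/2$ and $Q>1$, put $\ell=\log_QN$, and suppose that
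\begin{equation}\label{eq:cond}
\ln Q\ \ge\ 96\cdot 2^{16\ell}\ln(1/\eps).
\end{equation}
Then there is a randomized search with at most $Q^6$ queries that succeeds with probability at least $1/Q$ on every $\eps$-bad function.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:median} from Theorem~\ref{thm:search}]
Call $S\subseteq V$ \emph{good} if some member of $\cP$ agrees with $f$ on $S$. We need two standard facts.

First, $S$ is good if all its subsets of size at most two are good~\cite{BP75}. For $|S|\ge3$, drop each of three points of $S$ in turn, find members of $\cP$ for the three smaller sets by induction, and take their median.

Second, if $\{u\}$ and $\{v\}$ are good but $\{u,v\}$ is not, then there are signs $s,s'\in\{\pm1\}$ such that
\begin{equation}\label{eq:signs}
\text{no $g\in\cP$ has } s\,g(u)\ge s f(u)\text{ and } s'g(v)\le s'f(v).
\end{equation}
To see this, project $\cP$ to the coordinates $u,v$, and suppose that all four closed quadrants at $(f(u),f(v))$ meet the projection. Take a projected point with first coordinate $f(u)$. Its median with points from the two upper quadrants is $(f(u),y^+)$ for some $y^+\ge f(v)$. The lower quadrants likewise give $(f(u),y^-)$ with $y^-\le f(v)$. The median of these two points and a projected point with second coordinate $f(v)$ is $(f(u),f(v))$, a contradiction.

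For each pair of signs, form a monotone system on the complete bipartite graph between two copies of $V$. The left copy of $u$ has value $sf(u)$, and the right copy of $v$ has value $s'f(v)$. The edge $(u,v)$ forbids those $(x,y)$ for which no $g\in\cP$ has $sg(u)\ge x$ and $s'g(v)\le y$. Thus the edge is violated exactly when \eqref{eq:signs} holds, and members of $\cP$ violate nothing.

The tester samples $O(1/\eps)$ points and rejects if one of them is not good. It also runs the search $O(Q)$ times on each of the four systems, with $N=2n$ and parameter $\eps/32$, and rejects if it sees a violated edge. The error is one-sided.

Let $f$ be $\eps$-far. If at least $\eps n/2$ points are not good, the sample is likely to contain one. Otherwise, take a maximal family of disjoint pairs of good points, where no pair is good. The good points outside these pairs form a good set by the first fact, so there are at least $\eps n/4$ pairs. At least $\eps n/16$ of them share their signs in \eqref{eq:signs}. So the input to one of the four searches is $(\eps/32)$-bad, and the tester rejects with probability at least $2/3$.

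It remains to choose $Q$. Let $r'=\ln(2n)/\ln(32/\eps)\ge r/6$. For $Q=(2n)^{1/\ell}$, condition \eqref{eq:cond} reads $r'\ge96\,\ell\,2^{16\ell}$. This holds for $\ell=(\log_2r')/20$ once $r'$ exceeds an absolute constant. The tester then makes $O(Q^7)=n^{O(1/\log(2+r))}$ queries. For smaller $r'$, reading all of $f$ meets the bound.
\end{proof}

We turn to Theorem~\ref{thm:search}. Entropy and mutual information are in nats, and $\|\cdot\|$ is the Euclidean norm or the corresponding operator norm.

\paragraph{Fixing a distribution.} It is enough to give a search for each finitely supported distribution $\mu$ on $\eps$-bad functions. Indeed, a deterministic search maps each sequence of fewer than $Q^6$ answers to a next vertex. So the deterministic searches form a product of finite sets, which is compact. For a fixed $f$, success depends on finitely many coordinates of this product. Hence the Radon probability measures on searches that succeed on $f$ with probability at least $1/Q$ form a closed subset of a weak-$*$ compact space. By the finite minimax theorem, any finitely many of these subsets have a common point. By compactness, they all do.

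Fix $\mu$, and let $S$ be the finite set of values that its functions take. For every edge $e$ there is an increasing bijection $\psi_e:\R\to\R$ such that, for $x,y\in S$,
\[
(x,y)\in F_e\iff x>\psi_e(y).
\]
To construct it, note that for each $y\in S$ the allowed and forbidden values $x\in S$ are separated by an open gap of $S$, possibly unbounded. As $y$ increases, this gap stays put or moves right. So we can choose $\psi_e(y)$ in the gap, strictly increasing in $y$, and extend piecewise linearly. From now on, $f$ satisfies $e=(u,v)$ if and only if $f(u)\le\psi_e(f(v))$.

\paragraph{Parameters and weights.} Set
\[
m=\lceil\eps N\rceil,\qquad \lambda=\frac{\eps^3}{512},\qquad t=\left\lfloor\frac{\ln Q}{2\ln(1/\lambda)}\right\rfloor,\qquad k=\lceil Q^5\rceil .
\]
Since $\lambda\ge\eps^{12}$, condition \eqref{eq:cond} gives
\begin{equation}\label{eq:params}
Q\ge\eps^{-96}\ge2^{96},\qquad \lambda^{-2}\le\lambda^{-2t}\le Q\le\lambda^{-4t},\qquad 2\ell\le t\le\ln Q,\qquad \ln N\le(\ln Q)^2 .
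\end{equation}
For each $f$ in the support of $\mu$, fix a violated matching $M_f$ with exactly $m\le N/2$ edges. Let $\mathbf e$ be a uniformly random edge of $M_f$. A \emph{batch} is a list of $2k$ independent uniform vertices, together with their values under $f$.

Let $\nu$ be $\mu$ conditioned on some observations. Give each edge the weight $a(e)=\Pr_{\nu}[e\in M_f]$, and write $a(D)$ for the total weight of $D\subseteq E$. Let $A$ be the symmetric $N\times N$ matrix of these weights. Then $a(E)=m$, the law of $\mathbf e$ is $a/m$, all row sums of $A$ are at most $1$, and $\|A\|\le1$. We say that
\begin{itemize}
\item $\nu$ is \emph{stable} if, under $\nu$, the mutual information between $\mathbf e$ and a fresh batch is at most $1/32$;
\item $\nu$ is \emph{spread} if $\|A^t\one_z\|^2\le Q/N$ for every vertex $z$, where $\one_z$ is the unit vector at $z$.
\end{itemize}
The search rests on two lemmas, which we prove after analyzing it. Here $E[C]$ denotes the set of edges inside $C$.

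\begin{lemma}\label{lem:local}
If $\nu$ is not spread, then there are a real $x\ge1$ and a nonempty vertex set $C$ with $|C|\le N/Q^{x/2}$ and $a(E[C])\ge\lambda^{17x^2}|C|$.
\end{lemma}

\begin{lemma}\label{lem:guess}
If $\nu$ is stable and spread, then $f\sim\nu$ violates an independent edge drawn from $a/m$ with probability at least $\lambda$.
\end{lemma}

\paragraph{The search.} Let $Z_1,Z_2,\ldots$ be independent batches for $f\sim\mu$, and let $J=\lceil128\ln N\rceil$. The entropy of $\mathbf e$ is at most $2\ln N$. By the chain rule, some $j<J$ has $I(\mathbf e;Z_{j+1}\mid Z_1,\ldots,Z_j)\le1/64$. Fix such a $j$, and proceed as follows.

\begin{enumerate}
\item {\bf Read a small system.} If $N\le Q$, query every vertex and stop.
\item {\bf Sample.} Query $j$ batches, and let $\nu$ be $\mu$ conditioned on them.
\item {\bf If $\nu$ is spread, guess.} Draw an edge from $a/m$, query both its ends, and stop.
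\item {\bf Otherwise, recurse.} Take $x$ and $C$ from Lemma~\ref{lem:local}, and let $\eps'=\eps^{205x^2}$. Run the search on the induced system $G[C]$, with parameter $\eps'$ and the same $Q$. As its distribution, use that of $f|_C$ under $\nu$, conditioned on $f|_C$ being $\eps'$-bad.
\end{enumerate}

We check that step 4 is legitimate. It lowers $\ell$ by at least $x/2$ and multiplies $\ln(1/\eps)$ by $205x^2\le2^{8x}$, so \eqref{eq:cond} continues to hold. Next, put $\beta=\lambda^{17x^2}\ge\eps^{204x^2}\ge2\eps'$. The number of edges of $M_f$ inside $C$ is at most $|C|/2$ and has mean at least $\beta|C|$. It is therefore at least $\beta|C|/2$ with probability at least $\beta$. So the event on which we condition has probability at least $2\eps'$.

Step 2 is executed at most $2\ell\le\ln Q$ times, and each execution makes at most $256k(\ln Q)^2$ queries. With the last step, the total is less than $Q^6$.

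We show by induction on $N$ that the success probability is at least $1/(\eps^2Q)$. In step 1 it is $1$. Otherwise, Markov's inequality shows that $\nu$ is stable with probability at least $1/2$. Given a stable $\nu$, step 3 succeeds with probability at least $\lambda$, and step 4 with probability at least $2\eps'/(\eps'^2Q)$. Both are at least $2/(\eps^2Q)$, because $Q\ge\eps^{-96}$ and $\eps'\le\eps^2$. This proves Theorem~\ref{thm:search}, given the two lemmas.

\paragraph{Finding a dense set.} The proof of Lemma~\ref{lem:local} picks a step at which a concentrated walk spreads slowly, and takes a level set.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Take $z$ with $\|A^t\one_z\|^2>Q/N$, and let $y_i=A^i\one_z$. These vectors are nonnegative and have $\|y_i\|_1\le1$. Define $x_i$ by $\|y_i\|^2=Q^{x_i}/N$. Then $\ell=x_0\ge x_1\ge\cdots\ge x_t\ge1$, so some $i<t$ has
\[
\frac1{x_{i+1}}-\frac1{x_i}\le\frac1t .
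\]
Put $x=x_{i+1}$. Since $t\ge2\ell\ge2x$, we get $x_i\le2x$, and hence $x_i-x\le2x^2/t$. Write $b=\|y_{i+1}\|^2$ and $\rho=b/\|y_i\|^2$. By \eqref{eq:params}, $\rho\ge Q^{-2x^2/t}\ge\lambda^{8x^2}$.

Let $y=y_i+y_{i+1}$, so that $\langle y,Ay\rangle\ge2\langle y_{i+1},Ay_i\rangle=2b$. Let $g=\max(y-b/4,0)$ coordinatewise. Then
\[
\langle y,Ay\rangle-\langle g,Ag\rangle=\langle y-g,A(y+g)\rangle\le\frac b4\,\|y+g\|_1\le b .
\]
So $\langle g,Ag\rangle\ge b$, while $\|g\|^2\le4\|y_i\|^2=4b/\rho$. The support of $g$ has size at most $8/b=8N/Q^x\le N/Q^{x/2}$.

Let $\phi$ be the largest value of $a(E[C])/|C|$ over the nonempty sets $C=\{u:g_u^2>s\}$ with $s\ge0$. Integrating over $s$ gives $\sum_{uv\in E}a(uv)\min(g_u,g_v)^2\le\phi\|g\|^2$. The bound on the row sums gives $\sum_{uv\in E}a(uv)\max(g_u,g_v)^2\le\|g\|^2$. By Cauchy--Schwarz,
\[
b\le\langle g,Ag\rangle\le2\sqrt\phi\,\|g\|^2\le8\sqrt\phi\,b/\rho .
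\]
Thus $\phi\ge\rho^2/64\ge\lambda^{17x^2}$.
\end{proof}

\paragraph{Thresholds from samples.} The following notions are used only in the analysis. To \emph{transport} a real number along a walk in $G$, apply $\psi_e$ whenever the walk crosses an edge $e$ from $R$ to $L$, and apply $\psi_e^{-1}$ whenever it crosses from $L$ to $R$. Transport along a walk is an increasing bijection, and transport along the reversed walk is its inverse.

Given $f$ and a set $W$ of vertices, let $\Theta_x(W)$ be the set of numbers obtained by transporting some $f(w)$, $w\in W$, to the vertex $x$ along a walk of length at most $2t$. We say that $W$ \emph{certifies} the edge $e=(u,v)$ if there are $\theta\in\Theta_u(W)$ and $\theta'\in\Theta_v(W)$ with
\begin{equation}\label{eq:cert}
f(u)\le\theta\le\psi_e(\theta')\qquad\text{and}\qquad\theta'\le f(v).
\end{equation}
Enlarging $W$ can only certify more edges.

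\begin{lemma}\label{lem:cert}
Let $\nu$ be spread, fix $f$, and let $W$ consist of $k$ independent uniform vertices. The edges that are satisfied by $f$ but not certified by $W$ have expected total weight at most $3\lambda N$.
\end{lemma}

\begin{proof}
Let $D$ be any set of satisfied edges with $a(D)\ge2\lambda N$. We claim that the edges of $D$ certified by a single uniform vertex have expected weight at least $\lambda N/(36t^2Q^3)$.

Repeatedly delete from $D$ a vertex whose remaining incident weight is less than $\lambda$. This leaves an edge set $D'$ with $a(D')\ge\lambda N$, in which every remaining vertex has weighted degree at least $\lambda$. Let $P$ be the random walk on $D'$ with weights $a$. It is reversible with respect to the distribution proportional to weighted degree, and $P\le A/\lambda$ entrywise. So for $t\le j<2t$ and every vertex $x$ of $D'$,
\begin{equation}\label{eq:collision}
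\sum_wP^j(x,w)^2\le\lambda^{-4t}\|A^t\one_x\|^2\le Q^3/N .
\end{equation}

Draw $z$ from that stationary distribution. Run three independent $t$-step walks from $z$, ending at $w_1,w_2,w_3$. Let $\theta_i$ be $f(w_i)$ transported back to $z$ along the $i$th walk. By symmetry, $\theta_1$ is a median of the three with probability at least $1/3$. Suppose it is, and say $\theta_2\le\theta_1\le\theta_3$.

Transport $\theta_1$ outward along the second and third walks. This labels each position on the combined walk from $w_2$ through $z$ to $w_3$. The label at a visit to $x$ belongs to $\Theta_x(\{w_1\})$. At $w_2$ the value of $f$ is at most the label, and at $w_3$ it is at least the label. So at some step, $f$ is at most the label on one end and at least the label on the other. Let this step cross $e=(u,v)\in L\times R$, with labels $\theta=\psi_e(\theta')$ at $u$ and $\theta'$ at $v$. If $f(u)\le\theta$ and $f(v)\ge\theta'$, then \eqref{eq:cert} holds. Otherwise $f(u)\ge\theta$ and $f(v)\le\theta'$. As $e$ is satisfied, we then have
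\[
\theta\le f(u)\le\psi_e(f(v))\le\psi_e(\theta')=\theta .
\]
Equality holds throughout, and \eqref{eq:cert} holds again. In both cases $\{w_1\}$ certifies an edge of the second or third walk.

By a union bound and symmetry, there is an $i\le t$ such that $\{w_1\}$ certifies the $i$th edge of the second walk with probability at least $1/(6t)$. Let this step go from $x$ to $y$ along the edge $e$. Then $e$ has law $a/a(D')$ on $D'$. Given $(x,y)$, reversibility shows that $w_1$ has law $P^j(x,\cdot)$ with $j=t+i-1$. Let $W_e$ be the set of $w$ such that $\{w\}$ certifies $e$. By Jensen's inequality, Cauchy--Schwarz and \eqref{eq:collision},
\[
\frac1{36t^2}\le\E\big[P^j(x,W_e)^2\big]\le\frac{Q^3}N\,\E|W_e|=\frac{Q^3}{a(D')}\sum_{e\in D'}a(e)\frac{|W_e|}N .
\]
The last sum is the expected weight of $D'$ certified by a uniform vertex. This proves the claim.

Now reveal $W$ one vertex at a time. Let $D_i$ be the set of satisfied edges that the first $i$ vertices do not certify, and let $p=\Pr[a(D_k)\ge2\lambda N]$. The sets $D_i$ decrease, so at each step the claim applies with probability at least $p$. The total weight is at most $N/2$, so
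\[
kp\cdot\frac{\lambda N}{36t^2Q^3}\le\frac N2 .
\]
By \eqref{eq:params}, this gives $p\le18t^2Q^3/(\lambda k)\le\lambda$. Hence $\E\,a(D_k)\le2\lambda N+pN/2\le3\lambda N$.
\end{proof}

\paragraph{Guessing a violated edge.} We will show that many edges stay uncertified. By Lemma~\ref{lem:cert}, most of these must be violated. We need one spectral estimate, in which $\|\cdot\|_F$ is the Frobenius norm.

\begin{lemma}\label{lem:cov}
Let $\nu$ be spread, and let $(X_u)_{u\in L\cup R}$ be $\{0,1\}$-valued random variables with covariance matrix $\Sigma$. For every $D\subseteq E$,
\[
\sum_{uv\in D}a(uv)\Cov(X_u,X_v)\ge-\frac{\lambda N}8-\frac Q2\|\Sigma\|_F .
\]
\end{lemma}

\begin{proof}
Let $B$ be $A$ with all edges outside $D$ set to zero. The sum equals $\frac12\tr(B\Sigma)$. Since $0\le B\le A$ entrywise, we have $\|B\|\le1$ and
\[
\tr B^{2t}\le\tr A^{2t}=\sum_z\|A^t\one_z\|^2\le Q .
\]
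So at most $Q\lambda^{-2t}\le Q^2$ eigenvalues of $B$ exceed $\lambda$ in absolute value. Split $B=B_1+B_2$ accordingly, with $\|B_1\|_F\le Q$ and $\|B_2\|\le\lambda$. Then $\tr(B_1\Sigma)\ge-Q\|\Sigma\|_F$. As $\Sigma$ is positive semidefinite with trace at most $N/4$, we also have $\tr(B_2\Sigma)\ge-\lambda N/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:guess}]
Draw $f\sim\nu$ and a fresh batch. Let $W$ be the first $k$ vertices of the batch, and let $w_1,\ldots,w_k$ be the others. The weights $a$ remain those of $\nu$ throughout.

\emph{Rounding.} The list $W$ and its values determine every set $\Theta_x(W)$. This set cuts $\R$ into linearly ordered \emph{cells}: each threshold is a cell, and so is each of the remaining open intervals. Let $Y_x$ be the cell that contains $f(x)$. At most $2N^{2t}$ walks of length at most $2t$ end at $x$, so there are at most $N^{2t+3}$ cells. Given $W$ and its values, the entropy of $Y_x$ is thus at most $h:=(2t+3)\ln N\le5(\ln Q)^3$.

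\emph{Conditioning.} Let $\sigma_i$ consist of $W$, its values, and the pairs $(w_1,Y_{w_1}),\ldots,(w_i,Y_{w_i})$. Since $w_{i+1}$ is uniform and independent of $f$ and $\sigma_i$, the chain rule gives, for every vertex $u$,
\[
\sum_{i=0}^{k-1}\frac1N\sum_wI(Y_u;Y_w\mid\sigma_i)\le h .
\]
So we may fix $i$ such that $\sigma=\sigma_i$ satisfies $\sum_{u,w}I(Y_u;Y_w\mid\sigma)\le N^2h/k$.

Let $\eta=\eps/4$. For $u\in L$, let $c_u$ be the highest cell with $\Pr[Y_u\ge c_u\mid\sigma]\ge\eta$, and let $X_u$ indicate that $Y_u\ge c_u$. For $v\in R$, let $c_v$ be the lowest cell with $\Pr[Y_v\le c_v\mid\sigma]\ge\eta$, and let $X_v$ indicate that $Y_v\le c_v$. Let $\Sigma$ be the covariance matrix of these indicators given $\sigma$. For each value of $\sigma$, Pinsker's inequality bounds $\Sigma_{uw}^2$ by half the mutual information of $Y_u$ and $Y_w$. Therefore, using \eqref{eq:params},
\begin{equation}\label{eq:frob}
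\frac Q2\,\E\|\Sigma\|_F\le\frac{QN}2\sqrt{\frac h{2k}}\le\lambda N .
\end{equation}

\emph{Most of the weight is live.} Given $\sigma$, call $e=(u,v)$ \emph{live} if $p>\psi_e(p')$ for some real $p$ in a cell $\le c_u$ of $u$ and some real $p'$ in a cell $\ge c_v$ of $v$. Otherwise call it \emph{dead}. If $f$ violates a dead edge $(u,v)$, then $Y_u>c_u$ or $Y_v<c_v$. At each vertex this event has conditional probability less than $\eta$. Let $a_\sigma(e)=\Pr[e\in M_f\mid\sigma]$. As $M_f$ is a violated matching, we get $a_\sigma(\text{dead})\le\eta N\le m/4$.

Since $\sigma$ is a function of the batch and $\nu$ is stable, $I(\mathbf e;\sigma)\le1/32$. By Pinsker's and Jensen's inequalities, $\E\|a-a_\sigma\|_1\le m\sqrt{2/32}=m/4$. Hence
\begin{equation}\label{eq:live}
\E\,a(\text{live})\ge m/2\ge\eps N/2 .
\end{equation}

\emph{Live edges often go uncertified.} Suppose that $e=(u,v)$ is live, with witnesses $p,p'$, and that $X_u=X_v=1$. Then $W$ does not certify $e$. For suppose \eqref{eq:cert} held. The cell of $p$ is at most $c_u\le Y_u$, and $Y_u$ is at most the cell $\{\theta\}$. So $p\le\theta$, and symmetrically $p'\ge\theta'$. This gives $p\le\theta\le\psi_e(\theta')\le\psi_e(p')$, a contradiction.

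We have $\Pr[X_u=X_v=1\mid\sigma]\ge\eta^2+\Sigma_{uv}$. Apply Lemma~\ref{lem:cov} to the live edges for each value of $\sigma$, and average. By \eqref{eq:frob} and \eqref{eq:live}, the edges not certified by $W$ have expected weight at least
\[
\eta^2\cdot\frac{\eps N}2-\frac{\lambda N}8-\lambda N=16\lambda N-\frac{9\lambda N}8\ge14\lambda N .
\]
By Lemma~\ref{lem:cert}, satisfied edges account for at most $3\lambda N$ of this. So the violated edges have expected weight at least $11\lambda N\ge\lambda m$, as required.
\end{proof}

The proofs of Theorems~\ref{thm:search} and~\ref{thm:median} are now complete.

\subsection{Applications}\label{sec:apps}

\paragraph{Inequalities and Lipschitz functions.} Both statements from the introduction follow by checking closure under medians.

\begin{proof}[Proof of Corollary~\ref{cor:tvpi} and Theorem~\ref{thm:lip}]
The median is nondecreasing in each argument and commutes with every affine map of $\R$. So if $f_1,f_2,f_3$ all satisfy $\alpha f(u)\le c-\beta f(v)$, then so does their pointwise median. The median is also one of its arguments, so it respects any restriction on the range of a variable. Theorem~\ref{thm:median} now gives the corollary. The Lipschitz functions are the solutions of the system $f(u)-f(v)\le d(u,v)$, $u,v\in V$.
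\end{proof}

\paragraph{Lattices.} A \emph{sublattice} of $\R^V$ is a set closed under pointwise minimum and maximum.

\begin{corollary}\label{cor:lattice}
Membership in any nonempty sublattice of $\R^n$ can be tested with $q(n,\eps)$ queries.
\end{corollary}

\begin{proof}
We have $\med(x,y,z)=\max(\min(x,y),\min(y,z),\min(x,z))$.
\end{proof}

One example is the set of minimizers of a known submodular function. For another, fix complete strict preferences for $n$ applicants and $n$ positions, and describe an assignment by the rank that each applicant gives to his or her position. The stable matchings form a sublattice in this encoding~\cite{GI89}. So $q(n,\eps)$ queries of the form ``which position did this applicant get?'' suffice to test whether an assignment is a stable matching or is $\eps$-far from every stable matching.

\paragraph{Vector-valued maps.} Here a query returns the whole vector $f(v)$.

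\begin{corollary}
On every $n$-point metric space, the Lipschitz property of maps into $\ell_\infty^D$ can be tested with $O(D\cdot q(n,\eps/D))$ queries. This is $n^{o(1)}$ if $D/\eps=n^{o(1)}$.
\end{corollary}

\begin{proof}
A map into $\ell_\infty^D$ is Lipschitz exactly when all its coordinates are. If it is $\eps$-far, then some coordinate is $(\eps/D)$-far. Run the one-sided tester of Theorem~\ref{thm:lip} on each coordinate.
\end{proof}

\subsection{Non-Adaptive Testers}

A function on a directed acyclic graph is \emph{monotone} if $f(u)\le f(v)$ for every edge $(u,v)$. We use the following result.

\begin{theorem}[Yoshida~\cite{Yos26}]\label{thm:yoshida}
Fix $\delta>0$ and $0<\eps\le1/8$. For infinitely many $n$ there is an $n$-vertex bipartite graph, with edges directed from $L$ to $R$, on which every non-adaptive $\eps$-tester for monotonicity of real-valued functions makes $\Omega(n^{1/2-\delta})$ queries, even with two-sided error.
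\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nonadaptive}]
Take the graph from Theorem~\ref{thm:yoshida}. Put non-adjacent pairs in $L\times R$ at distance $5$, and all other pairs of distinct vertices at distance $4$. This is a metric. Fix an increasing bijection $\varphi:\R\to(0,1)$. Given $f$, let $g=\varphi\circ f+4$ on $L$ and $g=\varphi\circ f$ on $R$. One query to $f$ answers one query to $g$.

The pairs on which $g$ breaks the Lipschitz condition are exactly the edges $(u,v)$ with $f(u)>f(v)$. So $g$ is Lipschitz if $f$ is monotone. Conversely, suppose a Lipschitz function agrees with $g$ on a set $S$. Then $f$ violates no edge inside $S$. It can be made monotone by assigning very small values on $L\setminus S$ and very large values on $R\setminus S$. So $g$ is $\eps$-far whenever $f$ is, and a non-adaptive Lipschitz tester yields a non-adaptive monotonicity tester with the same number of queries.
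\end{proof}

\section{Conclusion}

No metric forces an adaptive Lipschitz tester to make polynomially many queries, and the same holds for every median-closed property of real-valued functions. This determines the exponent, but not the query complexity itself. The best published lower bound that we know for adaptive testers is the $\Omega(\log n)$ bound on the line~\cite{CDJS15}. Our upper bound is limited by step 4 of the search, which raises the density of the matching to a constant power each time it shrinks the graph by a factor $Q^{\Theta(1)}$. A recursion that lost only a constant factor in density would give $2^{O(\sqrt{\log n})}$ queries. Is such a recursion possible?

Our tester also does not estimate the distance to the property. The search is guaranteed to find some violated edge, but repeated runs might keep returning edges that share a few endpoints. It would be interesting to know whether the distance to the Lipschitz property can be approximated within $\eps n$ using $n^{o(1)}$ queries.

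Finally, the search computes conditional probabilities under an arbitrary distribution, and the minimax step is not constructive. We do not know whether $n^{o(1)}$ queries can be achieved by a tester that runs in polynomial time given the metric.

\end{document}
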